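\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathrm K}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\Flags}{\mathcal B}
\newcommand{\Boot}{\mathcal N}
\newcommand{\Fin}{\mathcal F}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\rr}{\mathfrak r}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
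\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Thick}{Thick}
\DeclareMathOperator{\Kos}{Kos}

\title{Stratification in Equivariant KK-Theory\\
and Strongly Self-Absorbing Actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Our aim in this paper is to classify the tensor ideals in the equivariant
bootstrap class of an arbitrary compact Lie group $G$, in terms of the prime
ideals of the representation ring $R(G)$. We shall then extend the result to
amenable Lie groups, and use it to classify strongly self-absorbing actions
on Kirchberg algebras.

The bootstrap class $\Boot_G$ consists of the separable $G$-$C^*$-algebras
that are $\KK^G$-equivalent to algebras of type I \cite{DEM}. When $G$ is
trivial, Dell'Ambrogio showed that its localizing subcategories correspond
to the subsets of $\Spec\Z$ \cite{D2}. His proof rests on the universal
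coefficient theorem. Equivariant versions of that theorem exist for
connected groups with torsion-free fundamental group \cite{RS} and for some
finite groups \cite{MeNa}, but none is known in general.

For finite $G$, Dell'Ambrogio conjectured that the Balmer spectrum of the
compact objects in $\Boot_G$ is $\Spec R(G)$ \cite{D1}. Dell'Ambrogio and
Martos conjectured that $\Boot_G$ is \emph{stratified}, meaning that its
localizing tensor ideals correspond to the subsets of the Balmer spectrum
\cite{DMa}. Extending \cite{DMe}, they proved both assertions for groups in
which every nontrivial element has prime order, and rationally for all
finite groups. We shall prove both conjectures, and we shall do so for every
compact Lie group.

The method is suggested by Block and Higson's account of the Weyl character
formula \cite{BH}. They write the formula as a pair of identities among
$\KK$-classes attached to the flag variety. They observe that such
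identities can be restricted to any closed subgroup, and that the
Baum-Connes isomorphism then carries them to noncompact groups. We shall
follow the same route. The identity that we need is
\[
[\pt\leftarrow\Flags]\otimes[\Flags\to\pt]=\id ,
\]
where $\Flags$ is the flag variety of a unitary group containing $G$. It is
due to Atiyah \cite{At}, and is derived from the Weyl formula in \cite{BH}.
From it we shall obtain, for each prime $\p$ of $R(G)$, an object $F_\p$
that behaves like a residue field.

The results are as follows. Define the \emph{support} of $A\in\Boot_G$ to be
the set of primes for which $A\otimes F_\p\ne0$. We shall show in
Section~\ref{sec-compact} that support gives bijections
\[
\begin{aligned}
\{\text{localizing ideals}\}&\longleftrightarrow
 \{\text{subsets of }\Spec R(G)\},\\
\{\text{thick ideals of compact objects}\}&\longleftrightarrow
 \{\text{subsets stable under specialization}\},\\
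\{\text{idempotents }\C\to E\}/{\cong}&\longleftrightarrow
 \{\text{subsets stable under generalization}\}.
\end{aligned}
\]
In Section~\ref{sec-amenable} we shall extend the first and third to all
amenable Lie groups, countable discrete amenable groups included. There
$\Spec R(G)$ is replaced by a set $X(G)$ that is assembled from the compact
subgroups.

Strongly self-absorbing actions were introduced by Szab\'o \cite{Sz1}.
Izumi and Ohara \cite{IO} recently took up the problem of classifying them,
for compact groups and within the bootstrap class, and obtained partial
results. In Section~\ref{sec-ssa} we shall combine the third bijection with
the Gabe-Szab\'o theorem \cite{GS}. For every amenable Lie group, the
strongly self-absorbing, isometrically shift-absorbing actions on Kirchberg
algebras in $\Boot_G$ are classified by the subsets of $X(G)$ that are
stable under generalization. For finite groups they all come from rings of
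fractions of $R(G)$. For every compact Lie group of positive dimension there
are others.

The closest earlier result outside $\KK$-theory is the theorem of Barthel,
Castellana, Heard, Naumann and Pol \cite{BCHNP} that modules over the
$G$-spectrum $KU_G$ are stratified when $G$ is finite. Given a monoidal
comparison of the two categories, the finite case of our stratification
theorem could be deduced from theirs; our proof uses neither. The general
pattern of the argument is that of Neeman \cite{Ne} and Benson, Iyengar and
Krause \cite{BIK}, and our residue objects for cyclic groups are constructed
as in Dell'Ambrogio and Stanley \cite{DS}. Reductions to abelian or cyclic
subgroups are familiar from the Atiyah-Segal completion theorem; see
\cite{AK,MNN}.

\section{Basic Localization Theory}

In this section we shall collect the formal properties of $\KK$-theory that
we need. Nothing here is essentially new. Lie groups are second countable,
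but they may have infinitely many components. A \emph{$G$-algebra} is a
separable complex $G$-$C^*$-algebra.

\subsection{The Kasparov Category}

Our reference is Meyer and Nest \cite{MN}. The category $\KK^G$ is
triangulated and has countable direct sums, so idempotent endomorphisms
split in it. We write $A[1]$ for the suspension, which has period two. From
now on $\otimes$ denotes the minimal tensor product. It is exact and
commutes with countable direct sums.

A triangulated subcategory is \emph{thick} if it is closed under summands,
and \emph{localizing} if it is closed under countable direct sums. We write
$\Thick(\mathcal S)\subseteq\Loc(\mathcal S)$ for the subcategories of these
two kinds generated by $\mathcal S$. An object $P$ is \emph{compact} if
$\KK^G_*(P,-)$ has countable values and commutes with countable direct sums.
If $\mathcal S$ is a countable set of compact objects, then the following
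hold \cite[Sec.~6]{MN}, \cite[Sec.~2]{D1}.
\begin{enumerate}
\item[(C1)] Every compact object in $\Loc(\mathcal S)$ lies in
$\Thick(\mathcal S)$.
\item[(C2)] There is an exact triangle $D\to\C\to E\to D[1]$ with
$D\in\Loc(\mathcal S)$ and $\KK^G_*(P,E)=0$ for all $P\in\mathcal S$.
\end{enumerate}

Suppose that $G$ is compact. Then $\C$ is a compact object, and
$\KK^G_*(\C,A)=\K^G_*(A)$. This functor detects isomorphisms between objects
of $\Loc(\C)$. We have $\K^G_0(\C)=R(G)$ and $\K^G_1(\C)=0$, and composition
and tensor product are $R(G)$-bilinear. By Segal's theorem \cite{Se}, $R(G)$
is a finitely generated ring, and $R(H)$ is a finitely generated
$R(G)$-module for each closed subgroup $H$.

\subsection{Induction and Restriction}

Restriction and induction are exact and preserve countable direct sums, and
\begin{equation}\label{eq-proj}
A\otimes\Ind_H^GB\cong\Ind_H^G(\Res_HA\otimes B).
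\end{equation}
If $G$ is compact, then $f\in R(G)$ acts on $\Ind_H^GB$ by the morphism
induced from $f|_H$, and
\begin{equation}\label{eq-frob}
\KK^G_*(A,\Ind_H^GB)\cong\KK^H_*(\Res_HA,B).
\end{equation}
See \cite[Sec.~3]{MN}. If $B$ is an $H$-algebra, then we denote by $gB$ the
corresponding $gHg^{-1}$-algebra.

\begin{lemma}\label{lem-mackey}
Let $H$ and $L$ be compact subgroups of a Lie group $G$, and let $B$ be an
$H$-algebra. Then $\Res_L\Ind_H^GB$ lies in the localizing subcategory
generated by the algebras
\[
\Ind_J^L\Res_J(gB),\qquad g\in G,\quad J=L\cap gHg^{-1}.
\]
If $G$ is compact, then it lies in the thick subcategory that they generate.
\end{lemma}

\begin{proof}
Triangulate the $L$-manifold $G/H$ equivariantly \cite{Il}, and filter the
sections of the bundle $G\times_HB$ by skeleta. Over an open cell
$L/J\times\mathbb R^k$, the $L$-equivariant principal bundle $G\to G/H$ is
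pulled back from $L/J$, by homotopy invariance. So the subquotients are
countable direct sums of suspensions of the algebras in the statement. The
sums are finite if $G$ is compact.

Let $Y\subseteq Y'$ be the inverse images in $G$ of two skeleta. The map
$C_0(Y')\to C_0(Y)$ has a completely positive contractive section, which we
may average over $L\times H$. Tensoring with $B$ and taking $H$-invariants,
we find that the extensions in our filtration are equivariantly semisplit.
They therefore give exact triangles.
\end{proof}

In the same way, if $G$ is compact and $M$ is a compact $G$-manifold, then
\begin{equation}\label{eq-cells}
C(M)\in\Thick\{\,C(G/J):J\text{ is an isotropy group of }M\,\}.
\end{equation}

\begin{definition}
Let $G$ be a compact Lie group. The \emph{bootstrap class} $\Boot_G$ is the
localizing subcategory generated by the algebras $\Ind_H^GM_n(\C)$, for all
closed subgroups $H$ and all actions of $H$ on matrix algebras. A
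subcategory of $\Boot_G$ is an \emph{ideal} if it is closed under tensor
product with objects of $\Boot_G$.
\end{definition}

This agrees with the description in the introduction \cite[Sec.~3]{DEM}. By
Lemma~\ref{lem-mackey} and \eqref{eq-proj}, the bootstrap classes are
preserved by restriction, induction and tensor product.

\subsection{Supports}

Let $G$ be a compact Lie group and let $R=R(G)$. For $f\in R$ let $\C/f$ be
the cone of $f\colon\C\to\C$, and put $A/f=A\otimes\C/f$. There is an exact
sequence
\begin{equation}\label{eq-koszul}
0\to\K^G_*(A)/f\K^G_*(A)\to\K^G_*(A/f)\to
\ker\bigl(f\mid\K^G_{*+1}(A)\bigr)\to0 .
\end{equation}
We shall often use three standard facts.
\begin{enumerate}
\item[(K1)] The element $f^2$ acts as zero on $A/f$.
\item[(K2)] If $f$ is nilpotent on $A$, then $A\in\Thick(A/f)$. (The
octahedral axiom puts $A/f^n$ in $\Thick(A/f)$, and
$A/f^n\cong A\oplus A[1]$ for large $n$.)
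\item[(K3)] If $f$ acts as zero on $B$, then every morphism $A\to B$ extends
to $A/f$.
\end{enumerate}

For a multiplicative set $\Sigma\subseteq R$, let $\C[\Sigma^{-1}]$ be the
homotopy colimit of a sequence $\C\to\C\to\cdots$ of elements of $\Sigma$ in
which each occurs infinitely often. Put
$A[\Sigma^{-1}]=A\otimes\C[\Sigma^{-1}]$. Its $\K$-theory is
$\K^G_*(A)[\Sigma^{-1}]$. Since $\C[\Sigma^{-1}]\in\Loc(\C)$, it follows
that $\Sigma$ acts invertibly on $\C[\Sigma^{-1}]$, and hence on
$A[\Sigma^{-1}]$. If $\Sigma$ acts invertibly on $B$, then
$B\cong B[\Sigma^{-1}]$, and the Milnor sequence gives
\begin{equation}\label{eq-local}
\KK^G_*(A[\Sigma^{-1}],B)\cong\KK^G_*(A,B).
\end{equation}
We use the customary abbreviations $A[1/f]$ and $A_\p$.

Choose generators $f_1,\dots,f_k$ for each prime $\p$, and define
\[
\Kos(\p)=\C/f_1\otimes\dots\otimes\C/f_k,\qquad Q(\p)=\Kos(\p)_\p .
\]
By \eqref{eq-koszul} and Nakayama's lemma, $\K^G_*(Q(\p))\ne0$.

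\begin{definition}
The \emph{support} of $A$ is $\supp A=\{\p:A\otimes Q(\p)\ne0\}$. An object
is \emph{concentrated at $\p$} if the elements of $\p$ act nilpotently on it
and all other elements of $R$ act invertibly.
\end{definition}

The object $Q(\p)$ is concentrated at $\p$. Objects that are concentrated at
different primes have tensor product zero. By (K2),
\begin{equation}\label{eq-conc}
A\in\Thick(A\otimes Q(\p))\quad\text{if $A$ is concentrated at $\p$.}
\end{equation}
Similarly $\supp\Kos(\p)$ is the set $V(\p)$ of primes that contain $\p$.

\begin{lemma}\label{lem-lg}
Every $G$-algebra $A$ lies in $\Loc\{A\otimes Q(\p):\p\in\Spec R\}$. In
particular, an object with empty support is zero.
\end{lemma}

\begin{proof}
It suffices to show that $\C$ lies in $\mathcal L=\Loc\{Q(\p)\}$. Call an
ideal $I\subseteq R$ good if $\mathcal L$ contains every object of
$\Loc(\C)$ on which $I$ acts nilpotently. If the zero ideal is not good,
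choose an ideal $I$ that is maximal among those that are not. It is proper.
Let $A\in\Loc(\C)$ be an object outside $\mathcal L$ on which $I$ acts
nilpotently.

For $f\notin I$ we have $A/f\in\mathcal L$, so $f$ is invertible on $A$ in
the Verdier quotient by $\mathcal L$. The quotient functor preserves
countable direct sums. So the cone of $A\to A[\Sigma^{-1}]$ lies in
$\mathcal L$, where $\Sigma$ is generated by $R\setminus I$. If $I$ is not
prime, then $\Sigma$ meets $I$ and $A[\Sigma^{-1}]=0$. If $I=\p$ is prime,
then $A_\p\in\Thick(A_\p\otimes Q(\p))\subseteq\mathcal L$ by
\eqref{eq-conc}. Either way $A\in\mathcal L$, a contradiction.
\end{proof}

\section{Stratification for Compact Groups}\label{sec-compact}

Let $G$ be a compact Lie group. The ring $R(G)$ is usually singular, and
$\C$ usually does not generate $\Boot_G$. We shall use the flag variety to
move to a situation in which both difficulties disappear.

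\subsection{Residue Objects}

If $S$ is a compact abelian Lie group, then $R(S)$ is the group ring of the
character group $\widehat S$.

\begin{definition}
A \emph{point} of $G$ is a pair $x=(S,\q)$, where $S\subseteq G$ is a
compact abelian subgroup and $\q$ is a prime of $R(S)$ that contains
$1-\chi$ for no nontrivial character $\chi$. The point \emph{lies over} the
inverse image of $\q$ in $R(G)$.
\end{definition}

Fix a point $x=(S,\q)$. If $J$ is a proper closed subgroup of $S$, then some
$1-\chi\notin\q$ restricts to zero in $R(J)$. Hence:
\begin{enumerate}
\item[(P)] Every algebra induced from $J$ to $S$ is annihilated by an
element outside $\q$, and every $S$-algebra concentrated at $\q$ restricts
to zero in $\KK^J$.
\end{enumerate}

The group $\widehat S$ embeds in the multiplicative group of the residue
field $k(\q)$. So its torsion subgroup is cyclic, of an order $m\notin\q$.
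Thus $S\cong\T^d\times\Z/m$ is topologically cyclic, and $R(S)[1/m]$ is
smooth over $\Z[1/m]$. In particular $R(S)_\q$ is a regular local ring.
Choose a regular system of parameters $r_1,\dots,r_e\in\q$ for it, and
define
\[
\kappa_x=\C_\q\otimes\C/r_1\otimes\dots\otimes\C/r_e\in\Boot_S,
\qquad F_x=\Ind_S^G\kappa_x\in\Boot_G .
\]
By \eqref{eq-koszul} and \eqref{eq-frob},
$\K^G_*(F_x)\cong\K^S_*(\kappa_x)=k(\q)$, in degree zero.

\begin{lemma}\label{lem-field}
The ideal $\q$ acts as zero on $\kappa_x$. If $B\in\Boot_S$, then
$B\otimes\kappa_x$ is a direct sum of copies of $\kappa_x$ and
$\kappa_x[1]$.
\end{lemma}

\begin{proof}
Let $Y=\C_\q/r_i$. Since $r_i$ is not a zero divisor in $R(S)_\q$, we have
$\K^S_1(Y)=0$. So the map
\[
\KK^S(Y,Y)\longrightarrow\KK^S(\C_\q,Y)=R(S)_\q/(r_i)
\]
is injective, and $r_i$ acts as zero on $Y$. This proves the first
assertion.

Next, $B_\q\in\Loc(\C)$ for every $B\in\Boot_S$. It suffices to check this
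on the generators $\Ind_J^SM_n(\C)$. If $J\ne S$, then the localization is
zero by (P). If $J=S$, then the generator is Morita equivalent to $\C$,
because a central extension of a topologically cyclic compact group by $\T$
is abelian, and therefore splits.

Choose a homogeneous basis for the countable $k(\q)$-vector space
$\K^S_*(B\otimes\kappa_x)$. By \eqref{eq-local} and (K3), each basis element
extends to a morphism into $B\otimes\kappa_x$ from $\kappa_x$ or
$\kappa_x[1]$. The sum of these morphisms is an isomorphism on $\K^S_*$
between objects of $\Loc(\C)$. So it is an isomorphism.
\end{proof}

The last argument also shows that $\kappa_x$ is independent of the choice of
parameters, up to isomorphism. So $F_x$ depends only on the conjugacy class
of $x$. If $x$ lies over $\p$, then $F_x$ is concentrated at $\p$, and $\p$
acts as zero on it.

\subsection{Descent from the Flag Variety}

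Embed $G$ in a unitary group $U(n)$ with flag variety $\Flags$. The unit map
$\C\to C(\Flags)$ has a left inverse in $\KK^{U(n)}$, namely the class
$[\Flags\to\pt]$ of the Dolbeault operator \cite[Prop.~4.9]{At},
\cite[Sec.~3]{BH}. This remains true after restriction to $G$. The isotropy
groups of $G$ on $\Flags$ are abelian. So by \eqref{eq-cells} and
\eqref{eq-proj},
\begin{equation}\label{eq-flag}
A\in\Thick\{\,\Ind_H^G\Res_HA:H\text{ closed and abelian}\,\}
\end{equation}
for every $G$-algebra $A$. It will matter below that no infinite direct sums
are involved.

\begin{proposition}\label{prop-descent}
If $A$ is concentrated at $\p$, then
\[
A\in\Thick\{\,A\otimes F_x:x\text{ lies over }\p\,\}.
\]
\end{proposition}

\begin{proof}
By \eqref{eq-flag} it suffices to place $\Ind_H^G\Res_HA$ in this
subcategory when $H$ is abelian. For some $N$, the ring $R(H)$ acts on
$\Res_HA$ through $R(H)_\p/\p^NR(H)_\p$. This ring is artinian, by Segal's
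theorem. So $\Res_HA$ is a finite direct sum of objects, each concentrated
at a prime of $R(H)$ over $\p$. Let $B$ be one of them, concentrated at
$\rr$.

Let $\chi_1,\dots,\chi_l$ generate the group
$\{\chi\in\widehat H:1-\chi\in\rr\}$, and let $S$ be the intersection of
their kernels. Then $R(S)=R(H)/(1-\chi_1,\dots,1-\chi_l)$. If $\q$ is the
image of $\rr$ in this quotient, then $x=(S,\q)$ is a point over $\p$.

By Bott periodicity, $\C/(1-\chi)$ is isomorphic to the algebra of functions
on the unit circle in the representation $\chi$. So (K2) gives
$B\in\Thick(B\otimes C(\T^l))$, where $H$ acts on $\T^l$ through the
$\chi_i$. All the isotropy groups of this action are equal to $S$, and
therefore
\[
B\in\Thick(\Ind_S^H\Res_SB).
\]
Now $\Res_SB$ is concentrated at $\q$. By (K2) again, it lies in the thick
subcategory generated by $\Res_SB\otimes\kappa_x$, which is a summand of
$\Res_SA\otimes\kappa_x$. Inducing to $G$, we find that
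$\Ind_H^GB\in\Thick(A\otimes F_x)$.
\end{proof}

\subsection{Points and Prime Ideals}

We shall show that only one object $F_x$ occurs in
Proposition~\ref{prop-descent}. This is a form of the description of
$\Spec R(G)$ given by Segal \cite{Se} and Bojanowska \cite{Bo}. We include a
proof within $\KK$-theory.

\begin{lemma}\label{lem-orth}
Let $(S,\q)$ and $(S',\q')$ be nonconjugate points over the same prime. If
$B$ is concentrated at $\q$ and $B'$ at $\q'$, then
$\KK^G_*(\Ind_S^GB,\Ind_{S'}^GB')=0$.
\end{lemma}

\begin{proof}
By \eqref{eq-frob} and Lemma~\ref{lem-mackey}, it suffices to show that
\[
\KK^{S'}_*\bigl(\Ind_J^{S'}\Res_J(gB),B'\bigr)=0,\qquad J=S'\cap gSg^{-1}.
\]
This follows from (P) unless $J=S'=gSg^{-1}$. In that case $g\q$ and $\q'$
are distinct primes over one prime of $R(G)$. They are incomparable, since
$R(S')$ is finite over $R(G)$. An element of $g\q\setminus\q'$ is nilpotent
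on $gB$ and invertible on $B'$, so the group is again zero.
\end{proof}

Denote by $u\in\K^G_0(Q(\p))$ the class of the canonical morphism
$\C\to Q(\p)$.

\begin{lemma}\label{lem-cyclic}
There is a morphism $\theta\colon Q'\to Q(\p)$, with $Q'$ concentrated at
$\p$, whose image on $\K^G_0$ is $R(G)_\p\cdot u$.
\end{lemma}

\begin{proof}
Suppose that $\K^G_*(Y)$ is a finitely generated $R(G)_\p$-module. The maps
$f^{m-1}$ and $\id$ on $Y$ extend to a morphism of triangles, and so give a
morphism $Y/f^m\to Y/f$ under $Y$. On the kernel terms in \eqref{eq-koszul}
it is multiplication by $f^{m-1}$, which is zero for large $m$. For such $m$
the image of $\K^G_*(Y/f^m)$ in $\K^G_*(Y/f)$ is equal to the image of
$\K^G_*(Y)$.

Let $Y_j=\C_\p\otimes\C/f_1\otimes\dots\otimes\C/f_j$, and let $\theta_0$ be
the identity on $Y'_0=Y_0$. Given
$\theta_{j-1}\colon Y'_{j-1}\to Y_{j-1}$, define $\theta_j$ to be the
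composition
\[
Y_j':=Y'_{j-1}/f_j^m\longrightarrow Y'_{j-1}/f_j
\xrightarrow{\ \theta_{j-1}\otimes\id\ }Y_j ,
\]
with $m$ large. By induction, its image in $\K$-theory is the image of
$\K^G_*(\C_\p)$. Take $\theta=\theta_k$.
\end{proof}

\begin{proposition}\label{prop-points}
Exactly one conjugacy class of points lies over each prime $\p$ of $R(G)$.
\end{proposition}

\begin{proof}
There is at least one, by Proposition~\ref{prop-descent}, since
$Q(\p)\ne0$. Suppose that there is more than one, and divide them into two
nonempty families. Let $\mathcal T_i$ be the thick subcategory generated by
the algebras $\Ind_S^GB$, with $(S,\q)$ in the $i$th family and $B$
concentrated at $\q$.

By Lemma~\ref{lem-orth} there are no nonzero morphisms between
$\mathcal T_1$ and $\mathcal T_2$, in either direction. So the sums
$A_1\oplus A_2$ with $A_i\in\mathcal T_i$ form a thick subcategory in which
every morphism is diagonal. By Proposition~\ref{prop-descent} it contains
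$Q'$ and $Q(\p)$. Write $Q(\p)=Q_1\oplus Q_2$.

Since $\theta$ is diagonal, $R(G)_\p\cdot u$ is the direct sum of its
intersections with $\K^G_0(Q_1)$ and $\K^G_0(Q_2)$. A cyclic module over a
local ring is indecomposable, so we may suppose that $u\in\K^G_0(Q_1)$.

Let $x$ belong to the second family. By \eqref{eq-local} and (K3), a nonzero
class in $\K^G_0(F_x)$ extends to a morphism $Q(\p)\to F_x$. This morphism
is nonzero on $u$, and hence on $Q_1$. But $F_x\in\mathcal T_2$, so this is
a contradiction.
\end{proof}

We may now write $F_\p$ in place of $F_x$.

\subsection{Classification of Ideals}

By \eqref{eq-conc} and Proposition~\ref{prop-descent}, both $F_\p$ and
$Q(\p)$ lie in $\Thick(F_\p\otimes Q(\p))$. So $\p\in\supp A$ if and only if
$A\otimes F_\p\ne0$, as in the introduction. If $A\in\Boot_G$, then by
Lemma~\ref{lem-field} and \eqref{eq-proj},
\begin{equation}\label{eq-sum}
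A\otimes F_\p\text{ is a direct sum of copies of }F_\p\text{ and }F_\p[1].
\end{equation}
Moreover, if $x=(S,\q)$ lies over $\p$, then
\begin{equation}\label{eq-supp}
\p\in\supp A\iff\Res_SA\otimes\kappa_x\ne0
\iff\K^S_*(\Res_SA\otimes\kappa_x)\ne0 .
\end{equation}
This brings us to the main result.

\begin{theorem}[Stratification]\label{thm-strat}
Let $G$ be a compact Lie group. The map
\[
Y\longmapsto\{\,A\in\Boot_G:\supp A\subseteq Y\,\}
\]
is a bijection from the subsets of $\Spec R(G)$ to the localizing ideals of
$\Boot_G$. For all $A,B\in\Boot_G$,
\begin{equation}\label{eq-tensor}
\supp(A\otimes B)=\supp A\cap\supp B .
\end{equation}
\end{theorem}

\begin{proof}
Formula \eqref{eq-tensor} follows from \eqref{eq-sum}. The displayed
subcategories are localizing ideals, and they are distinct because
$\supp F_\p=\{\p\}$.

If $A\in\Boot_G$, then $A\otimes Q(\p)\in\Loc(F_\p)$, by
Proposition~\ref{prop-descent} and \eqref{eq-sum}. So Lemma~\ref{lem-lg}
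gives
\begin{equation}\label{eq-gen}
A\in\Loc\{\,F_\p:\p\in\supp A\,\}.
\end{equation}
Let $\mathcal L$ be a localizing ideal, and let $Y$ be the union of the
supports of its objects. By \eqref{eq-sum}, $\mathcal L$ contains $F_\p$ for
all $\p\in Y$. By \eqref{eq-gen}, it contains every object with support in
$Y$.
\end{proof}

Let $\Fin_G$ be the thick subcategory generated by the algebras $C(G/H)$.
By \eqref{eq-cells} it is closed under tensor products, and it contains
$C(M)$ and $C_0(TM)$ for each closed $G$-manifold $M$. These two algebras
are dual objects in $\KK^G$, by Kasparov's Poincar\'e duality
\cite[Sec.~4]{Ka}. It follows that the objects of $\Fin_G$ are compact, and
that the groups of morphisms between them are finitely generated over
$R(G)$. There are countably many of them up to isomorphism. By
\eqref{eq-gen} we have $\Boot_G=\Loc(\Fin_G)$ (compare \cite{AK}). So by
(C1), $\Fin_G$ is precisely the class of compact objects in $\Boot_G$.

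\begin{theorem}\label{thm-balmer}
Support gives a bijection between the thick tensor ideals of $\Fin_G$ and
the subsets of $\Spec R(G)$ that are stable under specialization. The Balmer
spectrum of $\Fin_G$ is homeomorphic to $\Spec R(G)$.
\end{theorem}

\begin{proof}
Let $P\in\Fin_G$, and let $I$ be the annihilator of $\id_P$. If
$I\not\subseteq\p$, then $P_\p=0$. If $I\subseteq\p$, then $\KK^G_*(P,P_\p)$
is a nonzero finitely generated $R(G)_\p$-module, and Nakayama's lemma gives
$\KK^G_*(P,P\otimes Q(\p))\ne0$. So $\supp P$ is the closed set $V(I)$.
Every set that is stable under specialization is a union of supports
$\supp\Kos(\p)$.

Let $\mathcal J$ be a thick tensor ideal in $\Fin_G$. Then
$\Loc(\mathcal J)$ is a localizing ideal in $\Boot_G$. If $\supp P$ lies in
the union of the supports of the objects of $\mathcal J$, then
$P\in\Loc(\mathcal J)$ by Theorem~\ref{thm-strat}, and so $P\in\mathcal J$
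by (C1). This proves the first assertion. Together with \eqref{eq-tensor} it
shows that $\supp$ is a classifying support datum on a noetherian spectral
space. Such a space is the Balmer spectrum \cite[Thm.~5.2]{Ba}.
\end{proof}

\subsection{Idempotents}

\begin{definition}
An \emph{idempotent} in $\Boot_G$ is a morphism $e\colon\C\to E$ for which
$\id\otimes e\colon E\to E\otimes E$ is invertible. Equivalently,
$D\otimes E=0$, where $D$ is the fiber of $e$. Isomorphisms between
idempotents are required to commute with the morphisms from $\C$.
\end{definition}

\begin{theorem}\label{thm-idem}
The map $E\mapsto\supp E$ is a bijection from the isomorphism classes of
idempotents in $\Boot_G$ to the subsets of $\Spec R(G)$ that are stable
under generalization.
\end{theorem}

\begin{proof}
The supports of $D$ and $E$ cover $\Spec R(G)$, and they are disjoint by
\eqref{eq-tensor}. So if $E$ and $E'$ have the same support, then
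$D\otimes E'=0=D'\otimes E$. The morphisms $E\to E\otimes E'\leftarrow E'$
are then isomorphisms under $\C$. This proves injectivity.

Suppose that $\supp E$ is not stable under generalization. Then there are
primes $\p\subsetneq\p'$, with none between them, such that $\p\in\supp D$
and $\p'\in\supp E$. The object $Y=\Kos(\p)_{\p'}$ is supported in
$\{\p,\p'\}$. Choose $f\in\p'\setminus\p$. The objects $(D\otimes Y)/f$ and
$(E\otimes Y)[1/f]$ have empty support, so they are zero. Hence the
composition
\[
D\otimes Y\longrightarrow Y\longrightarrow Y[1/f]
\]
is an isomorphism. So $\K^G_*(Y)[1/f]$ is a quotient of $\K^G_*(Y)$, and is
finitely generated over $R(G)_{\p'}$. By Nakayama's lemma it is zero. But its
localization at $\p$ is $\K^G_*(Q(\p))\ne0$, a contradiction.

Finally, let $U$ be stable under generalization. It suffices to find
$e\colon\C\to E$ such that
\begin{equation}\label{eq-crit}
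e\otimes Q(\rr)\text{ is invertible for }\rr\in U,\qquad
E\otimes Q(\rr)=0\text{ for }\rr\notin U,
\end{equation}
for then $\supp E=U$ and $D\otimes E$ has empty support. Let $\Gamma_f$ be
the fiber of $\C\to\C[1/f]$. For $\p=(f_1,\dots,f_k)$, let $E^\p$ be the
cone of
\begin{equation}\label{eq-gamma}
\Gamma_{f_1}\otimes\dots\otimes\Gamma_{f_k}\longrightarrow\C .
\end{equation}
It satisfies \eqref{eq-crit} for the complement of $V(\p)$. List the primes
outside $U$ as $\p_1,\p_2,\dots$. The homotopy colimit of the objects
$E^{\p_1}\otimes\dots\otimes E^{\p_n}$ satisfies \eqref{eq-crit} for $U$.
\end{proof}

\begin{remark}
The conjecture in \cite{DMa} is phrased using the Balmer-Favi support, in
which $Q(\p)$ is replaced by the localization at $\p$ of the source of
\eqref{eq-gamma}. That object has support $\{\p\}$. So the two notions of
support agree, by \eqref{eq-tensor}.
\end{remark}

The obvious idempotents are the localizations $\C\to\C[\Sigma^{-1}]$. The
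support of such a localization is the set of primes that are disjoint from
$\Sigma$.

\begin{proposition}\label{prop-finite}
Every idempotent in $\Boot_G$ is isomorphic to a localization if and only if
$G$ is finite.
\end{proposition}

\begin{proof}
Let $G$ be finite. It suffices to find, for each prime $\p$, an element of
$R=R(G)$ whose zero set is $V(\p)$. The normalization $O$ of $R$ is a
product of rings of algebraic integers, and $NO\subseteq R$ for some integer
$N>0$. Since class groups are finite, the inverse image of $V(\p)$ in
$\Spec O$ is the zero set of some $f\in O$. Replacing $f$ by a power, we may
assume that it is idempotent in the finite ring $O/NO$. The subring $R/NO$
contains an idempotent that vanishes at exactly those of its primes that lie
in $V(\p)$. The two idempotents have the same zero set in $\Spec(O/NO)$, so
they are equal. Hence $f\in R$. Its zero set is $V(\p)$, because
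$\Spec O\to\Spec R$ is surjective.

If $G$ is infinite, then it contains a circle, and $\Z[t,t^{-1}]$ is finite
over $R(G)$. So $R(G)$ has a maximal ideal $\mathfrak m$ of height at least
two. By Krull's principal ideal theorem, no element has zero set
$\{\mathfrak m\}$. So $E^{\mathfrak m}$ is not a localization.
\end{proof}

\section{Baum-Connes and Amenable Groups}\label{sec-amenable}

In this section $G$ is an amenable Lie group, possibly discrete. We shall
use the Baum-Connes isomorphism to assemble the results for its compact
subgroups.

\subsection{Restriction to Compact Subgroups}

Call a compact subgroup \emph{large} if it is a maximal compact subgroup of
an open subgroup with finitely many components. Every compact subgroup lies
in a large one, and the large subgroups fall into countably many conjugacy
classes. We need two published results.
\begin{enumerate}
\item[(B1)] A $G$-algebra that is zero in $\KK^H$ for every compact subgroup
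$H$ is zero in $\KK^G$. This is the Higson-Kasparov theorem \cite{HK}, in
the form given in \cite[Sec.~8]{MN}.
\item[(B2)] For each large subgroup $H$ there is a finite-dimensional real
representation $W_H$ of $H$, and a natural isomorphism \cite[Sec.~3]{MN}
\[
\KK^G\bigl(\Ind_H^G(C_0(W_H)\otimes A),B\bigr)\cong\KK^H(A,\Res_HB).
\]
If $G$ is discrete, then $W_H=0$.
\end{enumerate}

\begin{definition}
Let $\Boot_G$ be the class of $G$-algebras that restrict into $\Boot_H$ for
every compact subgroup $H$. Let $X(G)$ be the set of conjugacy classes of
points $x=(S,\q)$ of $G$. For $A\in\Boot_G$ define
\[
\supp A=\{\,x\in X(G):\Res_SA\otimes\kappa_x\ne0\,\}.
\]
\end{definition}

For each compact subgroup $H$, Proposition~\ref{prop-points} gives a map
$\Spec R(H)=X(H)\to X(G)$. Denote by $Y_H$ the inverse image of a set
$Y\subseteq X(G)$. We say that $Y$ is \emph{stable under generalization} if
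every $Y_H$ is. If $G$ is compact, then these definitions agree with the
earlier ones.

By \eqref{eq-supp}, $(\supp A)_H=\supp\Res_HA$. So \eqref{eq-tensor} holds
in $\Boot_G$, and by (B1) an object of $\Boot_G$ with empty support is zero.
In addition, Lemma~\ref{lem-mackey} and (P) show that for $B\in\Boot_H$,
\begin{equation}\label{eq-indsupp}
\Ind_H^GB\in\Boot_G,\qquad
\supp\Ind_H^GB\subseteq\text{the image of $\supp B$ in }X(G).
\end{equation}

\subsection{Ideals and Idempotents}

\begin{theorem}\label{thm-amenable}
Let $G$ be an amenable Lie group. Support gives a bijection between the
localizing ideals of $\Boot_G$ and the subsets of $X(G)$. It also gives a
bijection between the isomorphism classes of idempotents in $\Boot_G$ and
the subsets of $X(G)$ that are stable under generalization.
\end{theorem}

\begin{proof}
We begin with idempotents. They are determined by their supports, exactly as
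in Theorem~\ref{thm-idem}. The supports are stable under generalization,
because restriction preserves idempotents.

Let $U$ be stable under generalization, with complement $V$. Consider the
objects
\[
\Ind_H^G(C_0(W_H)\otimes P),\qquad
H\text{ large},\quad P\in\Fin_H,\quad\supp P\subseteq V_H .
\]
They are compact by (B2), and there are countably many up to isomorphism.
Apply (C2) to them, to obtain $D\to\C\to E$. By \eqref{eq-indsupp}, $D$ and
$E$ lie in $\Boot_G$, and $\supp D\subseteq V$.

Fix a large subgroup $H$. The objects $B\in\Boot_H$ with $\KK^H_*(P,B)=0$
for all $P$ as above form a localizing subcategory. It is an ideal, because
\[
\KK^H_*(P,B\otimes C(M))\cong\KK^H_*(P\otimes C_0(TM),B)
\]
for each closed $H$-manifold $M$. It contains $\Res_HE$, by (B2). If
$\p\in V_H$, then it does not contain $F_\p$, since
$\supp\Kos(\p)\subseteq V_H$ and $\KK^H(\Kos(\p),F_\p)\ne0$ by (K3). So
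$\p\notin\supp\Res_HE$, by \eqref{eq-sum}. Hence $\supp E\subseteq U$. The
supports of $D$ and $E$ are thus disjoint, and they cover $X(G)$. So $E$ is
an idempotent with support $U$.

Now take $U=\emptyset$. Then $E=0$, and so $\C$ lies in the localizing
subcategory generated by the algebras $\Ind_H^GB$, with $H$ compact and
$B\in\Boot_H$. Tensor with $A\in\Boot_G$, and use \eqref{eq-proj} and
\eqref{eq-gen}. We obtain
\begin{equation}\label{eq-gen2}
A\in\Loc\{\,F_x:x\in\supp A\,\},\qquad F_x=\Ind_S^G\kappa_x .
\end{equation}
By \eqref{eq-indsupp}, $\supp F_x\subseteq\{x\}$. Equality holds, by
\eqref{eq-gen2} with $A=\C$. By Lemma~\ref{lem-field}, $A\otimes F_x$ is a
nonzero direct sum of copies of $F_x$ and $F_x[1]$ whenever $x\in\supp A$.
The classification of ideals now follows as in Theorem~\ref{thm-strat}.
\end{proof}

\begin{corollary}\label{cor-nuclear}
Every object of $\Boot_G$ is $\KK^G$-equivalent to a nuclear $G$-algebra.
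\end{corollary}

\begin{proof}
Every class in $\KK^G_1$ is represented, after stabilization, by an
equivariantly semisplit extension \cite{Th}. So the objects that are
equivalent to nuclear algebras form a localizing subcategory. It contains
the algebras $C_0(G/S)$, and hence the $F_x$. Now use \eqref{eq-gen2}.
\end{proof}

\section{Strongly Self-Absorbing Actions}\label{sec-ssa}

We continue to assume that $G$ is an amenable Lie group. It remains to
convert the classification of idempotents into a classification of actions.

\subsection{Actions and Idempotents}

An action $\alpha$ on a unital algebra $A$ is \emph{strongly self-absorbing}
if there are a cocycle conjugacy $(\varphi,w)$ from $A$ to $A\otimes A$ and
unitaries $v_n\in A\otimes A$ such that
\[
v_n(a\otimes1)v_n^*\to\varphi(a)\quad\text{and}\quad
v_n\,(\alpha_g\otimes\alpha_g)(v_n^*)\to w_g ,
\]
the second uniformly on compact sets. This is the definition in \cite{Sz2}.
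Such actions are called semi-strongly self-absorbing in \cite{Sz1}.

\begin{proposition}\label{prop-ssa}
If $A\in\Boot_G$ is strongly self-absorbing, then the unit map $\C\to A$ is
an idempotent. Two such algebras are related by a $\KK^G$-equivalence that
commutes with the unit maps if and only if they have the same support.
\end{proposition}

\begin{proof}
Let $S$ be a compact subgroup. The formula
$\Phi(\xi)(g)=\varphi(\xi(g))w_g$ defines an isomorphism
$A\rtimes S\to(A\otimes A)\rtimes S$. It is the pointwise limit of the
conjugates, by the multipliers $v_n$, of the map induced by
$a\mapsto a\otimes1$. So the cone $Y$ of $A\to A\otimes A$ has
$\K^S_*(Y)=0$. Since $\kappa_x\in\Loc(\C)$, it follows that
$\K^S_*(\Res_SY\otimes\kappa_x)=0$ for every point $x=(S,\q)$. By
Lemma~\ref{lem-field}, $Y$ has empty support, so it is zero. The second
assertion follows from Theorem~\ref{thm-amenable}.
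\end{proof}

\subsection{Classification}

An action is \emph{isometrically shift-absorbing} if there is an equivariant
linear map $s$ from $L^2(G)$ into the continuous part of Kirchberg's central
sequence algebra, with $s(\xi)^*s(\eta)=\langle\xi,\eta\rangle1$. The
property passes to cocycle perturbations, invariant corners and tensor
products. By a \emph{Kirchberg $G$-algebra} we shall mean a Kirchberg
algebra with such an action. For discrete $G$ these are exactly the
pointwise outer actions on Kirchberg algebras. Gabe and Szab\'o prove the
following for amenable $G$ \cite[Secs.~3, 5 and 6]{GS}.
\begin{enumerate}
\item[(G1)] Every nuclear $G$-algebra is $\KK^G$-equivalent to a Kirchberg
$G$-algebra $B$ that absorbs the trivial action on the compact operators.
\item[(G2)] For such $B$, every element of $\KK^G(\C,B)$ is the class of a
cocycle embedding $\C\to B$, that is, of a nonzero projection that is fixed
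by a cocycle perturbation of the action.
\item[(G3)] A $\KK^G$-equivalence between unital Kirchberg $G$-algebras that
commutes with the unit maps is the class of a cocycle conjugacy. If $G$ is
compact, then it is the class of a conjugacy.
\item[(G4)] Two unital cocycle embeddings between unital Kirchberg
$G$-algebras that have the same class in $\KK^G$ are asymptotically
unitarily equivalent.
\end{enumerate}

\begin{theorem}\label{thm-ssa}
Let $G$ be an amenable Lie group. Support gives a bijection from the cocycle
conjugacy classes of strongly self-absorbing Kirchberg $G$-algebras in
$\Boot_G$ to the subsets of $X(G)$ that are stable under generalization. If
$G$ is compact, then $X(G)=\Spec R(G)$, and the classification holds up to
conjugacy.
\end{theorem}

\begin{proof}
Cocycle conjugate actions are $\KK^G$-equivalent. So the map is well defined
and injective, by Proposition~\ref{prop-ssa}, Theorem~\ref{thm-amenable} and
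(G3).

Let $e\colon\C\to E$ be an idempotent. By Corollary~\ref{cor-nuclear} and
(G1), we may take $E$ to be an algebra $B$ as in (G2). After a cocycle
perturbation, $e$ is given by a nonzero invariant projection $p\in B$. Since
$B$ is simple, the inclusion of $A=pBp$ into $B$ is a $\KK^G$-equivalence.
So $A$ is a unital Kirchberg $G$-algebra whose unit map is isomorphic to
$e$.

The map $a\mapsto a\otimes1$ is therefore a $\KK^G$-equivalence from $A$ to
$A\otimes A$. By (G3) it has the same class as a cocycle conjugacy, and by
(G4) the two are asymptotically unitarily equivalent. So $A$ is strongly
self-absorbing.
\end{proof}

\begin{example}
If $G$ has no nontrivial compact subgroup, then $X(G)=\Spec\Z$. We recover
one action on each of $\mathcal O_2$, $\mathcal O_\infty$ and the tensor
products of $\mathcal O_\infty$ with UHF algebras of infinite type. Compare
\cite{TW,GS}.
\end{example}

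\begin{example}
Let $G$ be any finite group. By Propositions~\ref{prop-finite}
and~\ref{prop-ssa}, every strongly self-absorbing $A\in\Boot_G$, purely
infinite or not, is $\KK^G$-equivalent to some $\C[\Sigma^{-1}]$. In
particular $\K^H_0(A)=R(H)[\Sigma^{-1}]$ and $\K^H_1(A)=0$ for every
subgroup $H$.
\end{example}

\begin{example}
Let $G=\T$, so that $R=\Z[t,t^{-1}]$. Put $a=3$ and $b=t+1$, and let $A$ be
the Kirchberg $\T$-algebra whose support is the complement of the maximal
ideal $(a,b)$. It is the cone of $\Gamma_a\otimes\Gamma_b\to\C$. On
restriction to the trivial group, $a$ and $b$ become the coprime integers
$3$ and $2$. So the unit map is a $\KK$-equivalence, and
$A\cong\mathcal O_\infty$. Since $a,b$ is a regular sequence,
\[
\K^\T_0(A)=R,\qquad
\K^\T_1(A)=R[1/ab]\big/\bigl(R[1/a]+R[1/b]\bigr)\ne0 .
\]
This is a strongly self-absorbing circle action on $\mathcal O_\infty$ that
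has the same equivariant $\K_0$ as a point, but is not $\KK^\T$-equivalent
to a point.
\end{example}

\begin{thebibliography}{BCHNP}

\bibitem[AK]{AK} Y. Arano and Y. Kubota, A categorical perspective on the
Atiyah-Segal completion theorem in KK-theory, \emph{J. Noncommut. Geom.} 12
(2018).

\bibitem[At]{At} M. F. Atiyah, Bott periodicity and the index of elliptic
operators, \emph{Quart. J. Math. Oxford} 19 (1968).

\bibitem[Ba]{Ba} P. Balmer, The spectrum of prime ideals in tensor
triangulated categories, \emph{J. Reine Angew. Math.} 588 (2005).

\bibitem[BCHNP]{BCHNP} T. Barthel, N. Castellana, D. Heard, N. Naumann and
L. Pol, Quillen stratification in equivariant homotopy theory,
\emph{Invent. Math.} 239 (2025).

\bibitem[BIK]{BIK} D. Benson, S. Iyengar and H. Krause, Stratifying
triangulated categories, \emph{J. Topol.} 4 (2011).

\bibitem[BH]{BH} J. Block and N. Higson, Weyl character formula in
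KK-theory, arXiv preprint, June 2012.

\bibitem[Bo]{Bo} A. Bojanowska, The spectrum of equivariant K-theory,
\emph{Math. Z.} 183 (1983).

\bibitem[D1]{D1} I. Dell'Ambrogio, Tensor triangular geometry and KK-theory,
\emph{J. Homotopy Relat. Struct.} 5 (2010).

\bibitem[D2]{D2} I. Dell'Ambrogio, Localizing subcategories in the bootstrap
category of separable $C^*$-algebras, \emph{J. K-Theory} 8 (2011).

\bibitem[DEM]{DEM} I. Dell'Ambrogio, H. Emerson and R. Meyer, An equivariant
Lefschetz fixed-point formula for correspondences, \emph{Doc. Math.} 19
(2014).

\bibitem[DMa]{DMa} I. Dell'Ambrogio and R. Martos, Stratification in
equivariant Kasparov theory, arXiv preprint, 2024.

\bibitem[DMe]{DMe} I. Dell'Ambrogio and R. Meyer, The spectrum of
equivariant Kasparov theory for cyclic groups of prime order,
\emph{Ann. K-Theory} 6 (2021).

\bibitem[DS]{DS} I. Dell'Ambrogio and D. Stanley, Affine weakly regular
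tensor triangulated categories, \emph{Pacific J. Math.} 285 (2016).

\bibitem[GS]{GS} J. Gabe and G. Szab\'o, The dynamical Kirchberg-Phillips
theorem, \emph{Acta Math.} 232 (2024).

\bibitem[HK]{HK} N. Higson and G. Kasparov, E-theory and KK-theory for
groups which act properly and isometrically on Hilbert space,
\emph{Invent. Math.} 144 (2001).

\bibitem[Il]{Il} S. Illman, The equivariant triangulation theorem for
actions of compact Lie groups, \emph{Math. Ann.} 262 (1983).

\bibitem[IO]{IO} M. Izumi and K. Ohara, Toward the classification of
strongly self-absorbing $C^*$-dynamical systems of compact groups,
arXiv:2603.12966.

\bibitem[Ka]{Ka} G. Kasparov, Equivariant KK-theory and the Novikov
conjecture, \emph{Invent. Math.} 91 (1988).

\bibitem[MNN]{MNN} A. Mathew, N. Naumann and J. Noel, Nilpotence and descent
in equivariant stable homotopy theory, \emph{Adv. Math.} 305 (2017).

\bibitem[MeNa]{MeNa} R. Meyer and G. Nadareishvili, A universal coefficient
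theorem for actions of finite cyclic groups of squarefree order on
$C^*$-algebras, arXiv:2604.12529.

\bibitem[MN]{MN} R. Meyer and R. Nest, The Baum-Connes conjecture via
localisation of categories, \emph{Topology} 45 (2006).

\bibitem[Ne]{Ne} A. Neeman, The chromatic tower for $D(R)$, \emph{Topology}
31 (1992).

\bibitem[RS]{RS} J. Rosenberg and C. Schochet, The K\"unneth theorem and the
universal coefficient theorem for equivariant K-theory and KK-theory,
\emph{Mem. Amer. Math. Soc.} 62 (1986).

\bibitem[Se]{Se} G. Segal, The representation ring of a compact Lie group,
\emph{Publ. Math. IH\'ES} 34 (1968).

\bibitem[Sz1]{Sz1} G. Szab\'o, Strongly self-absorbing $C^*$-dynamical
systems, \emph{Trans. Amer. Math. Soc.} 370 (2018).

\bibitem[Sz2]{Sz2} G. Szab\'o, On a categorical framework for classifying
$C^*$-dynamics up to cocycle conjugacy, \emph{J. Funct. Anal.} 280 (2021).

\bibitem[Th]{Th} K. Thomsen, Equivariant KK-theory and $C^*$-extensions,
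\emph{K-Theory} 19 (2000).

\bibitem[TW]{TW} A. Toms and W. Winter, Strongly self-absorbing
$C^*$-algebras, \emph{Trans. Amer. Math. Soc.} 359 (2007).

\end{thebibliography}
\end{document}
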